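\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hR}{\widehat{R}}

\begin{document}

\title[Embedded resolution of threefolds]{Characteristic polygons, weighted centers, and embedded resolution of threefolds in residue characteristic $p>5$}
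\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove principalization of ideals and embedded resolution of hypersurfaces on excellent regular schemes of dimension four on which $30$ is invertible. There is no restriction on the multiplicity or on the imperfection of the residue fields. The centers are weighted, and they are read off from the point of a characteristic polygon at a fixed irrational height.
\end{abstract}

\maketitle

\section*{Introduction}

Hironaka's characteristic polyhedron \cite{Hi}, and its version for idealistic exponents due to Schober \cite{Sch}, were designed to measure the progress of an embedded resolution when there is no maximal contact. This has been carried out for surfaces. Embedded resolution of surfaces and principalization on regular threefolds are known by Abhyankar \cite{Abh}, Cossart, Jannsen and Saito \cite{CJS}, and Cossart and Piltant \cite{CP1}; see also \cite{CPS}. For threefolds, Cossart and Piltant \cite{CP2} proved resolution in the non-embedded sense. Recently, Perry and Schreieder \cite{PS} reported on log resolution for varieties over fields whose characteristic is large compared with the dimension. (Proofs in all dimensions have been announced in \cite{Hu,Ti}. We have not verified them and do not use them.)

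In this paper we solve the embedded problem for threefolds in a regular fourfold, in equal and in mixed characteristic, away from the primes $2$, $3$ and $5$. Let $Z$ be a connected excellent regular Noetherian scheme of dimension at most four on which $30$ is invertible.

\begin{MainThm}[Theorem \ref{Thm:main}(1)]
For every ideal $0\neq J\subset\cO_Z$ there is a projective birational morphism $Z'\to Z$, which is an isomorphism outside $V(J)$, such that $Z'$ is regular and $J\cO_{Z'}$ defines a divisor with simple normal crossings support.
\end{MainThm}

\begin{MainThm}[Theorem \ref{Thm:main}(2)]
For every reduced divisor $X\subset Z$ there is a projective birational morphism $Z'\to Z$, which is an isomorphism outside $\Sing(X)$, such that $Z'$ is regular and the preimage of $X$ has simple normal crossings. In particular, the strict transform of $X$ is regular.
\end{MainThm}

We use weighted blowups, following Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}. We present them by torus actions as in \cite{Wl}. As Abramovich, Quek and Schober \cite{AQS} do for plane curves, we obtain the centers from characteristic polyhedra.

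In characteristic zero one chooses the weights $(1,a,b,c)$ of the center to be lexicographically minimal. In dimension four and characteristic $p$ this invariant can get worse at a point with inseparable residue field extension (Example \ref{Ex:jump}). This is a relative of the phenomena in \cite{HP}. Our remedy is to fix an irrational number $\sigma$ slightly larger than $\frac13$ and to use
\[
A=\frac{1-\sigma b}{a}.
\]
This is the abscissa at height $\sigma$ of the boundary of a characteristic polygon, in coordinates which resemble Varchenko's adapted coordinates \cite{Va}. At an inseparable point a loss in $a$ is paid for by a gain in $b$.

\begin{MainThm}[Theorems \ref{Thm:drop} and \ref{Thm:semicont}]
Let $R$ be an excellent regular local ring of dimension at most four, with infinite residue field and $30\in R^\times$. Every non-zero proper ideal, say of order $m$, has a unique prepared center. The invariant $(m,A,1/c)$ takes values in a well-ordered set, does not increase under localization, and drops at every point of the weighted blowup of this center.
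\end{MainThm}

The invariant does not define a finite stratification, because infinitely many closed points of a curve can be worse than its generic point. In the last section we show that it suffices to take care of finitely many of them. As a result, the resolution is not claimed to be functorial. The restrictions on the dimension and on $p$ are used in Proposition \ref{Prop:key}. We prove nothing for $p\le5$ or in higher dimension.

\smallskip
\noindent{\em Remark on notation:}
All rings are excellent and $30$ is invertible in them. We fix an irrational number $\sigma$ with
\[
\tfrac13<\sigma<0.34 .
\]

\section{Slopes of pairs}

We first study the support function of the characteristic polyhedron of a pair $(J,m)$ which contains a monic polynomial of degree $m$.

\begin{Def}
Let $S$ be a regular domain with fraction field $E$. A \emph{system} over $S$ is a finite set $G\subset S[x]$ formed by a monic polynomial $f$ of degree $m$ and by polynomials of degree $<m$. Write $g(x+\varphi)=\sum_i g_i(\varphi)x^i$. For a real valuation $\nu$ of $E$ put
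\[
\gamma(\nu,\varphi)=\min_{g\in G,\ i<m}\frac{\nu(g_i(\varphi))}{m-i},
\qquad
\gamma(\nu)=\sup_{\varphi\in E}\gamma(\nu,\varphi).
\]
We call $\gamma(\nu)$ the \emph{slope}. For a prime ideal or prime element $\fp$ we write $\gamma_\fp=\gamma(\ord_\fp)$. The system is \emph{solvable} if $f=(x-\xi)^m$ with $\xi\in E$ and the other members vanish. Then $\xi\in S$. It is \emph{geometrically solvable} if this holds with $\xi$ algebraic over $E$.
\end{Def}

A module generated by polynomials of degree $\le m$, one of which is monic of degree $m$, is generated by a system, and we identify the two. In the geometrically solvable case $\xi$ is purely inseparable over $E$. Hence solvability is not affected by separable extensions.

A \emph{monomial valuation} is given by positive weights on a regular system of parameters at a prime of $S$. Let $\nu$ be monomial, suppose $h=\gamma(\nu,0)<\infty$, and give $x$ the weight $h$. The parts of weight $mh$ form the \emph{initial system}. If $\gamma(\nu,\varphi)>h$, then $\nu(\varphi)\geq h$ because $f$ is monic. Therefore
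\begin{equation}\label{eq:initial}
\gamma(\nu)=\gamma(\nu,0)\iff\text{the initial system is not solvable.}
\end{equation}

We use polyhedra in two situations. If $S=L[w_1,\dots,w_k]$ for a field $L$, then $\Pi(G)$ is the convex hull of the points $v/(m-i)$, where $x^iw^v$ occurs in $G$ and $i<m$. If $S=O[y]$ for a discrete valuation ring $O$ with parameter $U$, then $\Pi(G)$ is the convex hull of the points $(j,l)/(m-i)$, where $l$ is at least the order of a coefficient of $x^iy^j$.

Each bounded face carries a system, and we call the face solvable if this system is. The vertices of a solvable face are solvable and integral. Translating $x$ by a lift of $\xi$ \emph{dissolves} the face: the face disappears, the polyhedron shrinks, and the vertices off the face keep their systems \cite{Hi,Sch}. In the first situation, finitely many steps lead to a polytope without solvable vertices, which we call \emph{minimal}.

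\begin{Lem}\label{Lem:vertex}
\begin{enumerate}
\item If $v$ is a non-solvable vertex and $\nu$ is monomial in the given coordinates, then $\gamma(\nu)\le\langle\nu,v\rangle$.
\item Let $\nu_r$ have weights $(r,1)$ on the coordinates $(y,U)$. Suppose the initial system for $\nu_n$ is not solvable, and let $\mu$ be its slope $\gamma_y$. Then $\mu\le\gamma(\nu_n)/n$, and $\gamma(\nu_r)\le\gamma(\nu_n)+\mu(r-n)$ for all $r>0$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), dissolve the face cut out by $\nu$ as long as possible. The vertex $v$ survives, so this stops, and \eqref{eq:initial} applies. For (2), dissolve the left end of the face of $\nu_n$ as long as possible. We reach the non-solvable vertex $(\mu,\gamma(\nu_n)-n\mu)$.
\end{proof}

Consider the characteristic polynomial of multiplication by $g_i(x)$ on $S[x]/(f)$, for $g\in G$ and $i<m$. We call its $j$-th coefficient a \emph{norm form} of weight $M=j(m-i)$. A norm form $h$ is isobaric in the coefficients of $G$ and invariant under translations of $x$. So $\nu(h)\ge M\gamma(\nu)$ for all $\nu$. All norm forms vanish if and only if $G$ is geometrically solvable.

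The next lemma replaces a system by one polynomial, up to a small error. The iteration in its proof is modelled on that of Ax \cite{Ax}.

\begin{Lem}\label{Lem:Ax}
Let $G$ be a system over $L[w]$ and let $v$ be a non-solvable vertex of $\Pi=\Pi(G)$. Let $\varepsilon>0$ and finitely many monomial valuations $\nu$ at arbitrary primes be given, and let $r_\nu$ be the largest weight of $\nu$. There are $M\ge1$ and $h\in L[w]$, whose Newton polytope lies in $M\Pi$ and contains $Mv$, such that
\[
\gamma(\nu)\le \nu(h)/M+r_\nu/7+\varepsilon\qquad\text{for each of these }\nu .
\]
\end{Lem}

\begin{proof}
If the system of $v$ is not geometrically solvable, take a norm form which does not vanish on it. Otherwise $L$ has characteristic $p\geq7$, and the system of $v$ has a root $\xi=\lambda w^v$ in the perfection of $L[w]$. Write $m=qm'$, where $q$ is a power of $p$ and $p\nmid m'$. In the perfection define
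\[
\varphi_0=0,\qquad \varphi_{j+1}=\varphi_j-\big(f_{m-q}(\varphi_j)/m'\big)^{1/q}.
\]
The exponents of $\varphi_j$ lie in $\Pi$, and for $j\ge1$ its term at $v$ is $\xi$.

It suffices to bound $\gamma=\gamma(\nu,\varphi)$ for one arbitrary $\varphi$ for each $\nu$. (This shows first that $\gamma(\nu)<\infty$, since $\nu(h)/M$ is bounded in terms of $\Pi$.) Put $\delta_j=\varphi_j-\varphi$. Taylor expansion gives
\[
-m'\delta_{j+1}^q=\sum_{i=1}^q\binom{m-i}{q-i}f_{m-i}(\varphi)\,\delta_j^{q-i}.
\]
So the positive part of $\gamma-\nu(\delta_j)$ shrinks at least by the factor $1-1/q$ in each step. Choose $j\geq1$ with $\nu(\delta_j)\ge\gamma-\varepsilon$ for all $\nu$, and a power $Q$ of $p$ with $\varphi_j^Q\in L[w]$.

Let $q_0\ge p$ be the least power of $p$ with $\xi^{q_0}\in L[w]$. Adjoin the $w_i$ to a $p$-basis of $L$. Multiplying one of these elements by $1+T$ and fixing the others defines a Hasse derivation $(D_k)$ which preserves exponents. As $\xi^{q_0}$ is not a $p$-th power, we can arrange $D_1\xi^{q_0}\ne0$. Put $M=Q$ and
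\[
h=D_{Q/q_0}(\varphi_j^Q)=D_{Q/q_0}(\delta_j^Q).
\]
Its term at $Mv$ is $(D_1\xi^{q_0})^{Q/q_0}\neq 0$. The operator $D_{Q/q_0}$ is linear over $Q$-th powers, and by the Leibniz rule it lowers $\nu$ by at most $r_\nu Q/q_0$.
\end{proof}

Below we omit $\varepsilon$. It is either sent to zero or absorbed in a strict inequality. Counting the factors of $h$ gives the following.

\begin{Cor}\label{Cor:Ax}
Let $G$ be a non-solvable system over a polynomial ring.
\begin{enumerate}
\item Over $L[z]$, if $\Pi(G)\subset[0,\beta]$ and $\varpi$ is irreducible of degree $e$, then $\gamma_\varpi\le\beta/e+1/7$.
\item Over $L[y,U]$, suppose $\Pi(G)$ lies on a line $n\alpha+\beta=\mathrm{const}$ and its abscissas fill an interval of length $\ell$. Then $\gamma_{y-\lambda U^n}\le \ell+1/7$ for $\lambda\in L^\times$.
\item Let $G$ be homogeneous for positive weights, where $x$ has weight $1$. Up to scalars, at most one irreducible form $y$ of a given weight $a\le1$ has $\gamma_y>1/a-\sigma$.
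\end{enumerate}
\end{Cor}

For (3), note that two such forms would give $2(1/a-\sigma-1/7)<1/a$, whereas $2\sigma+2/7<1$.

\begin{Lem}\label{Lem:open}
The set of primes $\fp\subset S$ with $\gamma_\fp<\sigma$ is open, and its formation commutes with regular base change. Above such a prime the ideal $(G)$ has order $<m$. At any other prime there is $\varphi\in S_\fp$ with $\gamma(\ord_\fp,\varphi)>\sigma$.
\end{Lem}

\begin{proof}
If $G$ is not solvable modulo $\fp$, then $\gamma_\fp=0$. Otherwise a translation over $S_\fp$ gives $h=\gamma(\ord_\fp,0)>0$. If $h<1$, then $h\notin\IZ$, so $\gamma_\fp=h$ by \eqref{eq:initial}. This proves the last assertion. We claim that $\gamma_\fp<\sigma$ if and only if one of the following holds:
\begin{enumerate}
\item[(i)] some norm form of weight $M$ has order $<\sigma M$ at $\fp$;
\item[(ii)] $f$ has order $<\sigma m$ at all primes above $\fp$.
\end{enumerate}
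Both conditions exclude $\gamma(\ord_\fp,\varphi)>\sigma$. Conversely, let $\gamma_\fp=h<\sigma$ be attained at $\varphi=0$. If the initial system is not geometrically solvable, then (i) holds. Otherwise the initial form of $f$ is $(x^q-g)^{m/q}$, where $q\geq7$ is a power of $p$ and $g$ is not a $p$-th power. Only one prime above $\fp$ contains $f$. There $f$ has order $\le mh$ if $h>0$, and order $\le m/q$ if $h=0$. So (ii) holds.

Conditions (i) and (ii) are open and compatible with regular base change. Finally, a prime above $\fp$ at which $(G)$ has order $m$ is of the form $(\fp,x-\varphi)$, and then $\gamma_\fp\ge1$.
\end{proof}

\section{Centers and stable spaces}

\begin{Def}
Let $(R,\fm,\kappa)$ be a regular local ring of dimension $n\le4$ and let $J\neq 0$ be an ideal of order $m\ge1$. Give rational weights $1\ge a\ge b\ge c\ge0$ to regular parameters $x,y,z,t$. If $n<4$, the weights of the missing parameters are $0$. Let $F^s$ be the ideal generated by the monomials of weight $\ge s$. The filtration $F$ is called a \emph{center}. It is \emph{admissible} if $J\subset F^m$. Its \emph{support} is the ideal $I$ generated by the parameters of positive weight. Its \emph{value} is
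\[
A=(1-\sigma b)/a\in(0,\infty].
\]
The graded ring $\gr_F(R)$ is a polynomial ring over $R/I$. The \emph{initial space} is the image of $J$ in $\gr^m_F(R)\otimes\kappa$.
\end{Def}

As $\sigma$ is irrational, $A$ determines $(a,b)$. Raising weights preserves admissibility. Any regular parameters lying in $F^1,F^a,F^b,F^c$ respectively define the same center.

Let $K$ be an infinite field. Consider the polynomial ring in variables $x,y$ of weights $1,a$ and in one or two \emph{tail} variables of weight $b>0$. Let $V$ be a space of forms of weight $m$, of order $m$ at the origin. A monomial $x^iy^j\cdot(\text{tail monomial of degree }l)$ occurring in $V$, with $i<m$, gives the point $(\alpha,\beta)=(j,l)/(m-i)$. These points lie on the line $a\alpha+b\beta=1$, which passes through $(A,\sigma)$.

\begin{Def}
$V$ is \emph{stable} if the following hold in every system of homogeneous coordinates.
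\begin{enumerate}
\item[(R)] If $a>b$, some point has $\beta<\sigma$.
\item[(L)] If $a<1$, some point has $\beta>\sigma$. If $a=1$, some point has $\beta>0$.
\end{enumerate}
\end{Def}

\begin{Rk}\label{Rk:stable}
After a linear change of the variables of weight one, $V$ contains a polynomial monic in $x$, so it is a system. If $a=b$, choose the remaining coordinates generally. Then $V$ is stable if and only if
\begin{enumerate}
\item[(R$'$)] $\gamma_{\fp}<\sigma$, where $\fp$ is generated by the tail variables, and
\item[(L$'$)] every coordinate $y'\in K[y,\text{tail}]$ of weight $a$ has $\gamma_{y'}<A$ if $a<1$, and $\gamma_{y'}<1$ if $a=1$.
\end{enumerate}
Indeed, dissolving is a homogeneous change of $x$, so these slopes are the least ordinate and the least abscissa on a minimal polytope. Coordinates which violate (R) or (L) can be taken in the form $(x-\varphi,y',\text{tail})$ with $\varphi$, $y'$ and the tail free of $x$, because of the monic element. If $a=b$, then (L) implies that $V$ is not solvable, so (R$'$) holds for general coordinates by Lemma \ref{Lem:open}.
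\end{Rk}

\begin{Lem}\label{Lem:stable}
\begin{enumerate}
\item Stability is preserved by separable extensions of $K$.
\item Let $V$ be stable with tail $(z,t)$, in coordinates as in Remark \ref{Rk:stable}. Then its restriction to $t=Tz$ is stable over $K(T)$.
\item Let $O$ be a discrete valuation ring with infinite residue field. If a module of forms of weight $m$ in $O[x,y,z]$ has stable reduction, then it is stable over the fraction field.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $N=a/b$, and note that $A\geq 1/a-\sigma>\sigma$.

(1) Condition (R$'$) is preserved by Lemma \ref{Lem:open}. If (L$'$) fails over a separable extension, then by specialization it fails over a finite Galois extension. The offending $y'$ is unique up to a scalar by Corollary \ref{Cor:Ax}(3), so it descends to $K$.

(2) The rings $K(T)[y,z]$ and $K[y,z,t]$ have the same fraction field, and $\ord_z=\ord_{(z,t)}$. This gives (R$'$). A coordinate $y-\lambda(T)z^N$ corresponds to a prime $B_1(z,t)y-B_0(z,t)$. If $B_1$ is constant, we use (L$'$) for $V$. Otherwise this prime lies in $(z,t)$, and its slope is $<\sigma$ by Lemma \ref{Lem:open}.

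(3) Lift coordinates as in Remark \ref{Rk:stable}, and let $\pi$ be a parameter of $O$. The last assertion of Lemma \ref{Lem:open} shows $\gamma_{(\pi,z)}<\sigma$. Hence the slope is $<\sigma$ along $z$, and along $\lambda^{-1}y-z^N$ for $\lambda\notin O$. Let $y'=y-\lambda z^N$ with $\lambda\in O$. Dissolving in the coordinates $(y',z)$ only uses monomials with coefficients in $O$. So $\gamma_{y'}$ cannot decrease under reduction.
\end{proof}

\section{Deformations of stable spaces}

This section contains the main estimate. An automorphism of a weighted polynomial ring is \emph{lowering} if it adds to each variable a polynomial of smaller weighted degree.

\begin{Prop}\label{Prop:key}
Let $K$ be separably closed, and give $x,y,z$ the weights $(1,a,b)$, with $b>0$ and value $A$. Let $G$ be a system over $K[y,z]$ of weighted degree $\le m$, whose parts of weight $m$ span a stable space. Let $P\in\Spec K[x,y,z]$ be a point at which $(G)$ has order $m$. Suppose that the completed local ring at $P$ has an admissible center of value $A'\ge A$.

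Then $P$ is closed, $A'=A$, and a lowering automorphism carries each member of $G$ to its part of weight $m$.
\end{Prop}

\begin{proof}
Put $N=a/b$, $H=1/a$ and $\Lambda=\max\{1,A\}$. Then $H=A+\sigma/N\ge1$, so $A>0.66$. Let $(1,a',b')$ be the weights at $P$.

\smallskip
{\bf Step (0): reductions.}
If $b'=0$, then $A'$ is rational or infinite, so $A'>A$. In this case we raise the vanishing weights of the parameters at $P$ slightly, so that the center is defined over the local ring itself. We extend it to a closed point of $\overline{\{P\}}$ and again raise the vanishing weights. The strict inequality persists. So we may assume that $P$ is closed and $b'>0$.

Let $P_0$ be the image of $P$ in the $(y,z)$-plane. On the fiber over $P_0$ the polynomial $f$ has degree $m$ and order $m$ at $P$. Hence $P$ is rational over $P_0$, and some parameter of weight one is transversal to the fiber. By Weierstrass division the center is defined by $(x-\varphi,Y,U)$ with $\varphi,Y,U\in\cO_{P_0}$. Let $\nu_\rho$ have weights $(\rho,1)$ on $(Y,U)$, and put $r=a'/b'$. We have $1/b'=A'r+\sigma\geq r$, and $\nu_\rho/\rho\ge\nu_r/r$ on $\cO_{P_0}$ for $\rho\le r$. So admissibility gives
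\begin{equation}\label{eq:hyp}
\gamma(\nu_r)\ge A'r+\sigma,\qquad \gamma(\nu_\rho)\ge\Lambda\rho\quad(1\le\rho\le r).
\end{equation}

Choose coordinates as in Remark \ref{Rk:stable}. In $K[y,z]$ we now let $y$ have degree $N$ and $z$ degree $1$. Call $\psi\in K[z]$ \emph{allowed} if $\deg\psi\le N$. After any translation of $z$ and any allowed substitution $y\mapsto y+\psi$, the minimal polygon $\Pi$ of $G$ lies in the half plane $N\alpha+\beta\le NA+\sigma$. Its face on the boundary line has a right end $(\alpha_R,\beta_R)$ with $\beta_R<\sigma$. Its left end $(\alpha_L,\beta_L)$ has $\alpha_L<A$ if $a<1$, and $\alpha_L<1$ if $a=1$.

Let $h$ and $M$ be given by Lemma \ref{Lem:Ax} for the vertex $(\alpha_R,\beta_R)$. Then
\begin{equation}\label{eq:h}
\deg h\le MNH,\quad\text{and the leading form of $h$ has $z$-order }<M\sigma .
\end{equation}

{\bf Step (1): the position of $P_0$.}
Let $\varpi\in K[z]$ be the irreducible polynomial vanishing at $P_0$. Its degree $e$ is $1$ or at least $7$. Write $h=\varpi^kh'$ with $\varpi\nmid h'$. By \eqref{eq:h}, $k<M\sigma$ and $\deg_yh'\le MH-k/N$. If $P_0$ is not rational over $K[z]/(\varpi)$, it has degree $\geq7$ over this field. Then
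\[
\gamma(\nu_1)\le\sigma+(H+1)/7<\Lambda,
\]
contrary to \eqref{eq:hyp}. So $y-\psi$ vanishes at $P_0$ for some $\psi\in K[z]$.

We call $\nu_r$ \emph{vertical} if $r>1$ and $Y$ is tangent to $\varpi$. Then, for $\rho\le2$ and any such $\psi$, the valuation $\nu_\rho$ has weights $(1,\rho)$ on $(y-\psi,\varpi)$. From $\nu_2(h)\le2k+\deg_yh'$ we get $\gamma(\nu_2)\le A+2\sigma+2/7<2\Lambda$. So $r<2$ in the vertical case. In the non-vertical case we may take $U=\varpi$ and $Y=y-\psi_Y$ with $\psi_Y\in K[z]$.

\smallskip
{\bf Step (2): the case $e=1$.}
Let $P_0$ be the origin. In the vertical case, $\gamma(\nu_r)\le\alpha_R+\beta_Rr<Ar+\sigma$, because $\alpha_R+\beta_R\le A+\sigma$ and $\beta_R<A$. So this case does not occur. After an allowed substitution, $Y=y-\lambda z^n-\cdots$ with $\lambda\ne0$ and $n>N$, or $Y=y$ and $n=\infty$.

If $r\le N$, then $\gamma(\nu_r)\le\alpha_Rr+\beta_R\le Ar+\sigma$, and the last inequality is strict unless $r=N$. Hence $A'=A$. Replace $\varphi$ by the part of weight $<1$ of its Taylor series. In the coordinates $(x-\varphi,y,z)$ the system has no monomials of weight $<m$, so it is homogeneous. Composing the coordinate change with the inverse of its homogeneous part gives the required lowering automorphism.

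It remains to derive a contradiction in all other cases. Let $r>N$. For $N<\rho\le n$ we have $\gamma(\nu_\rho)\le\alpha_L\rho+\beta_L$. If $a=1$ this is $<\rho$, which is impossible. If $a<1$ it is $<A\rho+\sigma$. So $r>n$ and $\gamma(\nu_n)<An+\sigma$.

Put $\theta=n-N$. Let $(A-\chi,\beta)$ be the left end of the face of $\nu_n$. Then $\beta\le\sigma+N\chi$ and $\gamma(\nu_n)\le An+\sigma-\theta\chi$. Let $\mu$ be the slope of the system of this face along $y-\lambda z^n$. By Lemma \ref{Lem:vertex}(2) and Corollary \ref{Cor:Ax}(2),
\[
\gamma(\nu_r)\le\gamma(\nu_n)+\mu(r-n),\qquad
\mu\le\frac{\sigma+N\chi}{n}+\frac17,\qquad
\mu\le A+\frac{\sigma-\theta\chi}{n}.
\]
The first inequality and \eqref{eq:hyp} force $\mu>A$. As $n\geq2$, the second gives $\chi>A-\frac17-\frac\sigma2>\sigma$. Then the third gives $\theta<1$ and $\mu-A<\sigma$. Returning to the first, we get $\gamma(\nu_r)<Ar+\sigma$ if $r\le n+\theta$. So $r>n+\theta$.

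Now consider the face of $\Pi$ on which $n\alpha+\beta$ is \emph{maximal}. The maximum is at most $nH\le An+\sigma+\theta\sigma$. As $n>N$, the points of this face have $\alpha\ge\alpha_R$, hence $\beta<\sigma$. So its abscissas fill an interval of length $<\sigma/2$. Pass to the coordinates $(y-\lambda z^n,z)$ and dissolve the left end of this face as long as possible. By Corollary \ref{Cor:Ax}(2) we reach a non-solvable vertex of abscissa $<\sigma/2+1/7$. Therefore
\[
\gamma(\nu_\rho)\le An+\sigma+\theta\sigma+(\tfrac\sigma2+\tfrac17)(\rho-n)\qquad(n\le\rho\le n+1).
\]
For $\rho\ge n+\theta$ the right side is $<A\rho+\sigma$. For $\rho=n+1$ it is $<An+1\le\Lambda(n+1)$, since $\frac52\sigma+\frac17<1$. This contradicts \eqref{eq:hyp}, both for $r\le n+1$ and for $r>n+1$.

\smallskip
{\bf Step (3): the case $e\ge7$.}
Put $u=N/e$. Let $\nu$ have weights $(\rho,\rho')$ on parameters $(y-\psi,\varpi)$ at $P_0$. We claim that
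\begin{equation}\label{eq:ends}
\gamma(\nu)\le\alpha\rho+\Big(\frac\beta e+\frac17\Big)\rho',\qquad \beta=N(H-\alpha),
\end{equation}
where $\alpha=\alpha_{\max}>A$ is the largest abscissa of $\Pi$. If $\psi$ is allowed, the same holds for the least abscissa $\alpha_{\min}\le\alpha_L$ of the minimal polygon in the coordinates $(y-\psi,z)$. If $\alpha\notin\IZ$, the term $\frac17$ can be dropped.

Indeed, the face with abscissa $\alpha$ is not solvable and has ordinates in $[0,\beta]$. For $\alpha_{\max}$ its system is not changed by the substitution of $y-\psi$. Now use the polygon over $K[z]_{(\varpi)}$, and dissolve its lowest point of abscissa $\alpha$ as long as possible. By Corollary \ref{Cor:Ax}(1) over $K(y)$, we stop at height $\le\beta/e+1/7$. If $\alpha\notin\IZ$, nothing is dissolved. Lemma \ref{Lem:vertex}(1) gives the claim.

\smallskip
(a) \emph{The valuation $\nu_r$ is not monomial in $(y-\psi,\varpi)$ for an allowed $\psi$.}
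If $\alpha_{\min}<A$, a convex combination of the two bounds \eqref{eq:ends} gives $\gamma(\nu)\le A\rho+(\sigma+1)\rho'/7$. Otherwise $a=1$ and $A\le\alpha_{\min}<1$. Then $\gamma(\nu)\le\rho+\beta(\rho'/e-\rho/N)$ with $0<\beta<\sigma$, and $A=1-\sigma/N$. In all cases,
\begin{equation}\label{eq:allowed}
\gamma(\nu)<\rho\qquad\text{or}\qquad\gamma(\nu)\le A\rho+(\sigma+1)\rho'/7 .
\end{equation}
For $(\rho,\rho')=(r,1)$ or $(1,r)$ this contradicts \eqref{eq:hyp}.

\smallskip
(b) \emph{We may assume $r>4u$.}
We have $\alpha_{\max}=A+(\sigma-\beta)/N$ with $0\le\beta<\sigma$. For $\rho\le4N/7$ and $\rho'=1$, the bound \eqref{eq:ends} is therefore at most $A\rho+(4\sigma+1)/7<A\rho+\sigma$. So $r>4N/7\ge4u$ in the non-vertical case. The coefficient of $\rho'$ in \eqref{eq:ends} is $<A$, so in the vertical case we get $1>4N/7\geq4u$. In that case no allowed curve $y=\psi$ passes through $P_0$, by (a). We then replace $r$ by $1$, and keep only the second part of \eqref{eq:hyp}.

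\smallskip
(c) \emph{Every allowed $\psi$ has $\nu_r(y-\psi)\le r/2$.}
Suppose $n=\nu_r(y-\psi)>r/2$. By (a), $n<r$ is an integer. By \eqref{eq:allowed} and \eqref{eq:hyp}, $\gamma(\nu_n)<An+\sigma$. The polygon over $K[z]_{(\varpi)}$ has a non-solvable leftmost vertex of height $\le Hu+1/7$. So, once the face of $\nu_n$ is made non-solvable, its abscissas fill an interval of length $\le(Hu+1/7)/n$. By Corollary \ref{Cor:Ax}(2), its slope along the initial form of $Y$ is
\[
\mu\le Au/n+(\sigma+2)/7<Au/n+0.335 .
\]
If $N\le2$, then $u/n\le2/7$. If $N\ge2$, then $u/n<1/2$ and $A>0.83$. In both cases $\mu<A$, and Lemma \ref{Lem:vertex}(2) contradicts \eqref{eq:hyp}.

\smallskip
(d) \emph{An auxiliary curve.}
Put $n=\lfloor r\rfloor>u$ and $\tau=(n+u)/2n$. More than $en$ monomials $z^i$ and $yz^i$ have degree $\le(en+N)/2$. So there is a non-zero $B_1y-B_0$ of degree $\le(en+N)/2$ with $\varpi^n\mid B_1\psi_Y-B_0$. Necessarily $B_1\neq0$. Divide by the greatest common divisor of $B_0$ and $B_1$, and let $k$ be the $\varpi$-order of this divisor. We obtain an irreducible $C=B_1y-B_0$ whose degree $d$ satisfies
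\[
N\le d\le(en+N)/2-ek .
\]
Hence $s=n-k>n/2$, so $s>r/2$, and $d/(es)\le\tau$. Moreover $\varpi\nmid B_1$, and $Y$ vanishes to order $\ge s$ on the curve $C=0$. By (c) we have $d>N$.

Write $h=C^{\mu M}h'$ with $C\nmid h'$. The resultant of $C$ and $h'$ has degree $\le d\deg(h')/N$, and $\varpi$-order $\geq(s/r)\nu_r(h')$. As $\nu_r(C)\le r$, we get
\[
\frac{\nu_r(h)}{Mr}\le\mu+\tau\Big(H-\frac{\mu d}N\Big).
\]
By \eqref{eq:h}, either $B_1$ is not constant, $d\ge N+1$ and $\mu\le\sigma$, or $B_1$ is constant, $d\ge2$ and $\mu\le\sigma/d$. Evaluating at the extreme values of $\mu$ bounds the right side by
\[
A\tau+\sigma\max\{\tau/N,\ 1-\tau,\ 1/2\}\le A\tau+4\sigma/7 .
\]
Thus $\gamma(\nu_r)/r<A\tau+0.338$. By (b), $\tau<(5n+1)/8n$.

If $r=1$, then $\tau<5/8$, so $\gamma(\nu_1)<\Lambda$, a contradiction. Otherwise \eqref{eq:hyp} gives $A\tau>0.662$ and $A(1-\tau)+\sigma/r<0.338$. Hence
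\[
0.662\,\frac{3n-1}{5n+1}+\frac1{3n+3}<0.338 .
\]
For $n\le3$ the left side exceeds $0.38$. For $n\ge4$ its first term alone exceeds $0.34$. This is the final contradiction.
\end{proof}

Passing to the separable closure, we obtain

\begin{Cor}\label{Cor:cone}
Let $V\subset K[x,y,z]$ be stable, of value $A$. At a non-maximal homogeneous prime, either $V$ has order $<m$, or all admissible centers have value $<A$.
\end{Cor}

\section{Prepared centers and the invariant}

From now on $\kappa$ is infinite.

\begin{Def}
An admissible center is \emph{prepared} if it is of one of the following types.
\begin{enumerate}
\item[(0)] $a=0$, that is, $J=(x^m)$.
\item[(1)] $a>b=0$, and the initial forms of $J$, as a system over $(R/I)[y]$, have slope $<\sigma$ at the prime generated by $\fm$.
\item[(2)] $b>0$, and the initial space is stable once $c$ is raised to $b$ (if $n=4$). Moreover, if $c>0$, the initial space of the center itself is not contained in $\kappa[x',y',z']$ for any homogeneous coordinates $(x',y',z',t')$.
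\end{enumerate}
\end{Def}

If $a=1$ in type (1), we first make a linear change to get a monic element. As in Remark \ref{Rk:stable}, the condition does not depend on it.

\begin{Rk}\label{Rk:local}
By Lemma \ref{Lem:open}, being prepared of type (0) or (1) is an open condition along the support of an admissible center, and is preserved by regular local homomorphisms. Together with Lemma \ref{Lem:stable}(3), this shows that every prepared center stays prepared at each prime containing its support.
\end{Rk}

We call an admissible center \emph{semi-prepared} if it is prepared of type (0) or (1), or if its tail weights are equal and positive and its initial space is stable. For $n\le3$ this is the same as prepared.

\begin{Lem}\label{Lem:tau1}
Let $R$ be complete, and suppose that the image of $J$ in $\fm^m/\fm^{m+1}$ is spanned by $x^m$. Then there is a unique semi-prepared center.
\end{Lem}

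\begin{proof}
Given $(y,z,t)$, we can choose $x$ such that the polyhedron of the pair $(J,m)$ has no solvable vertex (\cite{Hi}, \cite[Theorem B]{Sch}). If this polyhedron is empty, then $J=(x^m)$, and only type (0) occurs. Otherwise project it to a polygon by adding the tail coordinates, and let $\gamma(r)$ be the minimum of $r\alpha+\beta$. This function is concave, and $\gamma(1)>1$. For $r\geq1$ let $C_r(y)$ be the filtration with weights $(\gamma(r),r,1,1)$. Its initial space is not solvable.

We first show that $C_r(y)$ is the only filtration with parameters $(x',y,\dots)$ and weights $(\gamma',r,1,1)$, where $x'\equiv x \bmod\fm^2$, in which $J$ has weight $\geq m\gamma'$ and non-solvable initial space. Let $h$ be the weight of $x'$ modulo $x$. Suppose $h<\min\{\gamma(r),\gamma'\}$. For the weights $(h,r,1,1)$, an element of order $m$ would have as its initial form both a multiple of $x^m$ and a multiple of $x'^m$. This is impossible. So $x$ and $x'$ define the same filtration when given the weight $\min\{\gamma(r),\gamma'\}$. Non-solvability now forces $\gamma'=\gamma(r)$.

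Let $N(y)$ be the supremum of all $r\ge1$ such that $\gamma(r)\ge r$ and the face of $r\alpha+\beta$ has a point with $\beta<\sigma$. Put $N(y)=1$ if there is no such $r$. For $r<N(y)$ we have $\gamma(r)>r$, and the whole face has $\beta<\sigma$, so (L) fails. Hence a semi-prepared center with $b>0$ is, up to scaling, $C_{N(y)}(y)$. The centers of type (1) are exactly the limits of the rescaled $C_r(y)$, as $r\to\infty$, for $N(y)=\infty$. Indeed, both conditions say that the leftmost vertex is $(1/a,\beta)$ with $a\le1$ and $\beta<\sigma$.

\emph{Uniqueness.} It suffices to show that $C_r(y)=C_r(y')$ for $r\le\min\{N(y),N(y')\}$. This holds for $r=1$. Suppose it holds for an integer $k<\min\{N(y),N(y')\}$. The initial system of $C_k$ has slope $>\gamma(k)/k-\sigma$ along both $y$ and $y'$. By Corollary \ref{Cor:Ax}(3) their initial forms are proportional. So $y'$ has weight $\ge r$ in $C_r(y)$ for those $r\in[k,k+1]$ in question. The characterization above gives $C_r(y)=C_r(y')$.

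\emph{Existence.} Suppose $N(y)<\infty$ and $C_{N(y)}(y)$ is not stable. It satisfies (R), so (L) fails. We cannot have $a=1$, since the initial space would then be solvable. So all points have $\beta<\sigma$ in some coordinates $(x',y')$, and $N(y')>N(y)$. The initial forms of $y$ and $y'$ are then not proportional. Hence $N(y)$ is an integer, and we may take $y'\equiv y \bmod\fm^{N(y)}$. If this process does not stop, it converges to an element $y$ with $N(y)=\infty$.
\end{proof}

Let $C$ be an admissible center with positive weights $(w_1,\dots,w_k,w_k,\dots,w_k)$, where $k<n$. A \emph{refinement} of $C$ is an admissible center with weights $(w_1,\dots,w_k,u,\dots,u)$ which becomes $C$ when $u$ is raised to $w_k$. It is \emph{final} if $u=0$, or if its initial space cannot be written in the first $k$ members of a system of homogeneous coordinates. A space of forms is \emph{rigid} if no non-trivial lowering automorphism over a separable extension of the ground field fixes all its elements.

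\begin{Lem}\label{Lem:refine}
Let $R$ be complete. Then $C$ has a final refinement. It is unique, provided the initial space of $C$ is rigid whenever it is written in $k$ coordinates.
\end{Lem}

\begin{proof}
If a refinement is not final, we change coordinates and lower $u$, until $u=0$ or a monomial involving the last variables gets weight $m$. The values of $1/u$ which occur form a discrete set. For $u<w_k$ we can take the coordinate change to be the identity modulo the last variables. The order of the terms it adds then tends to infinity as $u\to0$. So the process stops or converges to a refinement with $u=0$.

Consider two final refinements, with $u\ge u'$, first parameters $x_i$ and $x_i'$, and common last parameters $t$. Let $u_0\ge u$ be minimal such that they agree when $t$ has weight $u_0$. Suppose $u_0>u$. In the graded ring for $u_0$ write $x'=g(x,t)$. Each initial form is a polynomial in $x$ and also a polynomial in $x'$. So it is fixed by $g(\cdot,0)^{-1}\circ g(\cdot,t)$, which is a lowering automorphism over $\kappa(t)$. By rigidity $g$ does not involve $t$. Then the filtrations agree for slightly smaller weights, a contradiction. So $u_0=u$, and $u'=u$ because the first refinement is final.
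\end{proof}

\begin{Prop}\label{Prop:unique}
If $R$ is complete, then $J$ has a unique prepared center. Moreover, stable spaces in three variables are rigid.
\end{Prop}

\begin{proof}
There is a unique semi-prepared center. Indeed, if Lemma \ref{Lem:tau1} does not apply, every admissible center has $a=1$. For $n=2$ we take the $\fm$-adic center. For $n>2$ the semi-prepared centers are the final refinements of the $\fm$-adic center, for $k=2$. Lemma \ref{Lem:refine} applies, because binary forms of degree $m$ fixed by a non-zero translation are multiples of the $m$-th power of one linear form. This settles $n\le3$.

Let $V\subset K[x,y,z]$ be stable and fixed elementwise by a lowering automorphism $g$. By Lemma \ref{Lem:stable}(1) we may assume that $g$ is defined over $K$. Suppose $P=g(0)\ne0$. The prepared center of $(V)$ has type (2) at $P$, hence at infinitely many points of the curve $\IG_m\cdot P$. At the generic point of this curve $V$ has order $m$, and the prepared center has type (1) by Corollary \ref{Cor:cone}. This contradicts Remark \ref{Rk:local} and uniqueness for $n=3$. So $g(0)=0$. By uniqueness $g$ preserves the center at the origin, so $g$ is the identity.

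For $n=4$ and $b>0$, the prepared centers are the final refinements of the semi-prepared center, for $k=3$. Lemma \ref{Lem:refine} now applies.
\end{proof}

\begin{Def}
We put $\inv(R,J)=(m,A,1/c)$, computed from the prepared center of $J\hR$, with $1/0=\infty$. These triples are ordered lexicographically. The unit ideal gets the smallest invariant $0$.
\end{Def}

\begin{Lem}\label{Lem:inv}
\begin{enumerate}
\item The invariants form a well-ordered set.
\item Let $R\to R'$ be flat and local, with $\fm R'=\fm'$ and separable residue field extension. Then prepared centers stay prepared, and $\inv$ does not change.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Fix $m$. If $b=0$ or $a=b$, then $1/a\in\frac1{m!}\IZ\cup\{\infty\}$, and $A$ is $1/a$ or $1/a-\sigma$. Otherwise the line $a\alpha+b\beta=1$ contains points $(\alpha_R,\beta_R)$ and $(\alpha_L,\beta_L)$ of $\frac1{m!}\IZ^2_{\ge0}$ with $\beta_R<\sigma$ and $\alpha_L<\alpha_R$. (If $a=1$, take $(1,0)$ as the first.) If $A$ is bounded, then $\alpha_R,\beta_R,\alpha_L$ take finitely many values, and $A$ increases with $\beta_L$. Finally, for fixed $(m,a,b)$ the values of $1/c$ form a discrete set, since a monomial involving $t$ has weight $m$.

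(2) By Remark \ref{Rk:local} and Lemma \ref{Lem:stable}(1), only the last condition of type (2) needs proof. Suppose the initial space $V$ lies in $\kappa'[x',y',z']$. By specialization we may assume that $\kappa'/\kappa$ is finite Galois. The center with weights $(1,a,b,0)$ in these coordinates is prepared for $(V)\subset\kappa'[[x,y,z,t]]$. So it is Galois invariant. Hence so is the subring $\kappa'[x',y',z']$, which is spanned by the forms of weight $s$ in $F^s$, $s\geq0$. This subring descends to $\kappa$, a contradiction.
\end{proof}

\section{Weighted blowups and semicontinuity}

Let a center have parameters $x_i$ of positive weights $w_i$. Let $\ell$ be \emph{twice} the least common denominator of the $w_i$, and put
\[
B=R[s,x_i'],\qquad x_i'=x_i/s^{\ell w_i},\qquad B_+=\Spec B\setminus V((x'_i)_i).
\]
The ring $B$ is regular and $\IZ$-graded, and $B/(s)=\gr_F(R)$. The \emph{weighted blowup} is $[B_+/\IG_m]$. It is proper over $\Spec R$ and an isomorphism off the support \cite{ATW,Wl}. Its points are the homogeneous primes in $B_+$. If $J\subset F^m$, the \emph{transform} of $J$ is $J'=s^{-\ell m}JB$.

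A homogeneous prime $\xi\in B_+$ above $\fm$ contains $s$ and is properly contained in the homogeneous maximal ideal. So $\dim B_\xi\le n$.

\begin{Lem}\label{Lem:restrict}
Let $e\in R$ be a regular parameter such that $J$ still has order $m$ in $R/(e)$. If $J$ has an admissible center of value $A$, then its image has one of value $\ge A$.
\end{Lem}

\begin{proof}
We may assume that the tail weights are equal. If the linear part of $e$ involves a tail variable, we take $e$ as the last parameter and omit it.

If not, but it involves $y$, then $y\in(x)+\fm^2$ in $R/(e)$. Give $x$ the weight $1$ and the tail the weight $b'=\max\{b,a/2\}$. This is admissible, of value at least $1/b'-\sigma\ge A$.

In the remaining case $x\in\fm^2$ in $R/(e)$. Give $y$ the weight $\max\{a,1/2\}$ and the tail the weight $b'=\max\{b,1/2\}$. Then $J$ has weight $\geq m$ and order $m$, so $a=1$. The value is at least $1/b'-\sigma\ge1-\sigma b$.
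\end{proof}

\begin{Thm}\label{Thm:drop}
Suppose the center is prepared. Then $\inv(B_\xi,J')<\inv(R,J)$ for every homogeneous prime $\xi\in B_+$ above $\fm$.
\end{Thm}

\begin{proof}
Modulo $s$ the ideal $J'$ is generated by the initial forms of $J$. We may assume that one of them is monic of degree $m$ in $x$. So the order at $\xi$ is at most $m$, and we may assume that it equals $m$. This excludes type (0). It also excludes type (1), by Lemma \ref{Lem:open}, since then $y\notin\xi$.

In type (2) we show that the value drops. Suppose it does not. By Lemma \ref{Lem:restrict}, the initial space $V$ has an admissible center of value $\ge A$ at the point $\xi$ of $\Spec(\gr_F(R)\otimes\kappa)$. For $c=0$ this contradicts Corollary \ref{Cor:cone}. So let $c>0$.

If $c<b$, then $V_0=V|_{t=0}$ is stable by definition. If $c=b$, we extend $\kappa$ to $\kappa(T)$ and replace $t$ by $t-Tz$. Then $V_0$ is stable by Lemma \ref{Lem:stable}(2), and the center stays prepared by Lemma \ref{Lem:inv}(2). Lemma \ref{Lem:restrict} and Corollary \ref{Cor:cone} show that $t\notin\xi$.

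Now apply Proposition \ref{Prop:key} over the separable closure of $\kappa(t)$. A lowering automorphism carries each $g\in V$ to $g|_{t=0}$. It is unique, because $V_0$ is rigid. So it is defined over $\kappa(t)$ and compatible with the action of $\IG_m$ with weights $(1,a,b,c)$. Its non-trivial coefficients are therefore constant multiples of positive powers of $t$. It is thus a homogeneous change of coordinates of $\kappa[x,y,z,t]$ which eliminates $t$ from $V$. But the center is prepared.
\end{proof}

\begin{Ex}\label{Ex:jump}
Let $\kappa$ have characteristic $p$, let $u\in\kappa\setminus\kappa^p$, and consider
\[
x^p+uy^p+(z^p-ut^p)^{p+2}.
\]
The prepared center has weights $(1,1,\frac1{p+2},\frac1{p+2})$. At the point $x=y=U=0$ of the exceptional divisor, where $U=(z/t)^p-u$, the transform is
\[
X^p-Uy^p+t^{p(p+2)}U^{p+2},\qquad X=x+yz/t .
\]
The codimension of the directrix has fallen from two to one, so the lexicographic invariant is worse. The new prepared center has weights $(1,\frac{p+1}{p+2},\frac p{p+2},0)$. The value has dropped from $1-\frac\sigma{p+2}$ to $1-\frac{p\sigma-1}{p+1}$.
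\end{Ex}

\begin{Thm}\label{Thm:semicont}
The prepared center of $J\hR$ is defined over $R$. For every prime $\eta$ we have $\inv(R_\eta,J)\le\inv(R,J)$, with equality if and only if $\eta$ contains the support.
\end{Thm}

\begin{proof}
We first prove the second assertion for complete rings, by induction on the invariant. If $\eta\supset I$, we use Remark \ref{Rk:local}. Otherwise take a valuation $v$ dominating $R/\eta$, and extend it monomially by giving $s$ the value $\min_i v(x_i)/\ell w_i$. Its center is a homogeneous prime $\xi\in B_+$ above $\fm$. It contains $\eta'=B\cap\eta R[s^{\pm1}]$. Lemma \ref{Lem:inv}(2), Theorem \ref{Thm:drop}, and the induction hypothesis for the completion of $B_\xi$ give
\[
\inv(R_\eta,J)=\inv(B_{\eta'},J')\le\inv(B_\xi,J')<\inv(R,J).
\]

Now let $R$ be arbitrary. We argue by induction on $\dim R$. Let $\widehat I\subset\hR$ be the support and put $\zeta=\widehat I\cap R$. Suppose $\widehat I$ is not minimal over $\zeta\hR$. Then $\operatorname{ht}\zeta<\operatorname{ht}\widehat I\le3$. So $R_\zeta$ has a prepared center of type (0) or (1). It stays prepared in $\hR_{\widehat I}$, where its support is not the maximal ideal. This contradicts uniqueness.

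So $\widehat I$ is minimal over $\zeta\hR$. All primes minimal over $\zeta\hR$ have the same invariant, by Lemma \ref{Lem:inv}(2). Hence they all contain $\widehat I$, and $\zeta\hR=\widehat I$. The ideals of the prepared center at $\zeta$ are primary to the maximal ideal, so they come from $\zeta$-primary ideals of $R$. The extensions of these to $\hR$ and the ideals $F^s$ are $\widehat I$-primary and agree at $\widehat I$. So they are equal, and the parameters can be chosen in $R$. The second assertion now descends from $\hR$ by Lemma \ref{Lem:inv}(2).
\end{proof}

\section{Principalization and embedded resolution}

Write $Z=[(Z\times\IG_m)/\IG_m]$. We consider the stacks $\cY=[Y/T]$ obtained from $Z$ by weighted blowups and localizations. Here $Y$ is regular and covered by invariant affine open sets. The split torus $T$ acts with finite stabilizers and generically freely. A \emph{center} on $\cY$ is an invariant filtration of $\cO_Y$, given near its support by homogeneous parameters with fixed weights. Its blowup is $[B_+/(T\times\IG_m)]$.

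A point $y$ of $\cY$ is a homogeneous prime. Its local ring $R_y$ on $Y$ has an infinite residue field. Its \emph{codimension} $\dim R_y$ is at most four, and does not increase under blowup. We put $\inv(y)=\inv(R_y,J)$. Inverting the homogeneous elements outside $y$ gives the localization $\cY_y$.

The prepared center of $R_y$ is $T$-invariant. To see this, apply uniqueness and Lemma \ref{Lem:inv}(2) to the action and to the projection $T\times Y\to Y$. So the center can be defined by homogeneous parameters, and it gives a center on $\cY_y$.

\begin{Def}
A \emph{run} for $(\cY,J)$ is a finite sequence of weighted blowups $\cY_k\to\dots\to\cY_0=\cY$, with labels $\iota_0>\dots>\iota_{k-1}$ in the set of invariants, such that:
\begin{enumerate}
\item the center on $\cY_j$ has the weights prescribed by $\iota_j=(m,A,1/c)$, we have $J_j\subset F^m$, and $J_{j+1}$ is the transform of $J_j$;
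\item at each point of its support of codimension $\le3$, this center is prepared and the invariant is $\iota_j$;
\item $J_0=J$, and $J_k$ is the unit ideal.
\end{enumerate}
Steps with empty center may be inserted or deleted.
\end{Def}

Nothing is required at points of codimension four. If there are none, a run is unique. Indeed, a point with invariant $\ge\iota_j$ off the $j$-th center would never be touched again. So a non-empty center is the prepared center along the locus of the maximal invariant.

\begin{Lem}\label{Lem:glue}
Suppose that every $\cY_y$ has a run. Then any run on an open substack $\mathcal U\subset\cY$ extends to a run on $\cY$. Only labels of the given runs are used.
\end{Lem}

\begin{proof}
By Noetherian induction it suffices to extend the run across a generic point $y$ of $\cY\setminus\mathcal U$. Spread out the run on $\cY_y$ to a neighborhood $\mathcal W$, keeping (1) and (3). By properness we may shrink $\mathcal W$ so as to remove any closed subset of a blowup which does not meet the preimage of $\cY_y$.

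In particular, we may assume that the generic points of all supports lie over $\cY_y$. This gives (2) for supports of codimension $\ge3$. For the other supports, the locus where (2) could fail is closed, by Remark \ref{Rk:local}. We may assume that its generic points lie over $\cY_y$, and then they have codimension four. So we have a run on $\mathcal W$.

The points of $\cY_y\cap\mathcal U=\cY_y\setminus\{y\}$ have codimension $\le3$. So the two runs agree there. After shrinking $\mathcal W$ they agree on $\mathcal U\cap\mathcal W$, and we glue them label by label.
\end{proof}

\begin{Thm}\label{Thm:run}
Every $(\cY,J)$ has a run, and any run on an open substack extends to $\cY$.
\end{Thm}

\begin{proof}
By Lemma \ref{Lem:glue} it suffices to show that $\cY_y$ has a run with labels $\le\inv(y)$. We use induction on $\inv(y)$. For the unit ideal there is nothing to do. Otherwise blow up the prepared center on $\cY_y$, with label $\inv(y)$. Condition (2) holds by Remark \ref{Rk:local}. By Theorems \ref{Thm:drop} and \ref{Thm:semicont}, all points of the blowup have smaller invariants. By induction and Lemma \ref{Lem:glue}, the blowup has a run with labels $<\inv(y)$.
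\end{proof}

Next we show that the exceptional divisors have normal crossings. This is the purpose of the factor two in $\ell$. Marking divisors by stabilizers is familiar from destackification \cite{Be}. Call a prime divisor of $Y$ a \emph{mirror} if some element of order two of $T$ acts trivially on it.

\begin{Lem}\label{Lem:mirror}
The components of the exceptional locus of a sequence of weighted blowups are mirrors. The mirrors have simple normal crossings, and this remains true if one adds an invariant regular divisor.
\end{Lem}

\begin{proof}
The numbers $\ell w_i$ are even, so $-1\in\IG_m$ acts trivially on $V(s)$. Strict transforms of mirrors are mirrors.

Fix a point. The involutions belonging to the mirrors through it commute and act trivially on its residue field. Since $2$ is invertible, we can choose regular parameters which are eigenvectors for all of them. We can include a homogeneous equation of the given regular divisor. Each involution acts non-trivially, so it changes the sign of some parameter. This parameter vanishes on the mirror, and hence defines it.
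\end{proof}

To return to schemes we use the following results of Abramovich and Temkin \cite[Theorems 1.1.2 and 1.1.3]{AT}. Let a torus $T$ act on a regular scheme $Y$, preserving each component of a simple normal crossings divisor $D$. Suppose that the action is relatively affine, with quotient $\overline Y$, and free over a dense open set $W\subset\overline Y$. Then there is a blowup $Z_1\to\overline Y$, trivial over $W$, such that $Z_1$ is logarithmically regular. Its boundary is the union of the exceptional divisor and the preimage of $D/\!/T$.

Further, a logarithmically regular scheme has a projective resolution on which the preimage of the boundary has simple normal crossings. This resolution is trivial where the scheme is already regular with such a boundary (\cite[(10.4)]{Ka}, \cite[\S5]{Ni}).

\begin{Thm}\label{Thm:main}
Let $Z$ be a connected excellent regular Noetherian scheme of dimension at most four on which $30$ is invertible.
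\begin{enumerate}
\item Every ideal $J\neq0$ becomes a divisor with simple normal crossings support on a regular projective modification of $Z$ which is trivial outside $V(J)$.
\item The preimage of a reduced divisor $X$ has simple normal crossings, and its strict transform is regular, on a regular projective modification of $Z$ which is trivial outside $\Sing(X)$.
\end{enumerate}
\end{Thm}

\begin{proof}
For (1), let $[Y/T]$ be the end of a run. Then $J\cO_Y$ is invertible. Its support $D$ is the exceptional locus, which has simple normal crossings by Lemma \ref{Lem:mirror}. Put $W=Z\setminus V(J)$.

For (2), let $J$ be the ideal of $X$ and put $W=Z\setminus\Sing(X)$. On $W$ there is a run with one step, with center $X\cap W$ and label $(1,\infty,\infty)$. Extend it to $Z$ by Theorem \ref{Thm:run}, and let $[Y/T]$ be the stack just before this step. It is isomorphic to $Z$ over $W$. The strict transform of $X$ is a union of connected components of the next center, so it is regular. By Lemma \ref{Lem:mirror} the reduced preimage $D$ of $X$ has simple normal crossings.

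In both cases the action is relatively affine, and $\overline Y$ is projective over $Z$. Indeed, since the stabilizers are finite, the quotient after a weighted blowup is the $\operatorname{Proj}$ of the invariants of the Rees algebra $\bigoplus_{j\geq0} F^{j/\ell}$ over the previous quotient. In case (1), $J$ is invertible on $\overline Y$, because it is generated by invariant functions. In case (2), the components of the strict transform of $X$ are disjoint on $\overline Y$. The two quoted results now give the modification, and it is trivial over $W$.
\end{proof}

\begin{Cor}
Let $X\to Z$ be proper and generically finite of degree $d$, with $X$ integral and $Z$ as above. If $d!$ is invertible on $Z$, then $X$ has a resolution of singularities. In particular, every modification of $Z$ has one.
\end{Cor}

\begin{proof}
Apply Theorem \ref{Thm:main}(1) to the product of two ideals: one whose blowup flattens $X\to Z$, and one whose zero set contains the branch locus. The normalization of $Z'$ in the function field of $X$ maps to $X$. It is tamely ramified along a simple normal crossings divisor. By Abhyankar's lemma it is logarithmically regular, so it has a resolution \cite{Ni}.
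\end{proof}

\begin{thebibliography}{ATW}

\bibitem[Abh]{Abh} S.~S. Abhyankar, \emph{Resolution of singularities of embedded algebraic surfaces}, Academic Press, 1966.

\bibitem[AQS]{AQS} D. Abramovich, M.~H. Quek, B. Schober, \emph{Torus actions, weighted blow-ups, and desingularization of plane curves}, arXiv:2507.01232.

\bibitem[AT]{AT} D. Abramovich, M. Temkin, \emph{Torification of diagonalizable group actions on toroidal schemes}, J. Algebra 472 (2017); arXiv:1407.2629.

\bibitem[ATW]{ATW} D. Abramovich, M. Temkin, J. W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).

\bibitem[Ax]{Ax} J. Ax, \emph{Zeros of polynomials over local fields -- the Galois action}, J. Algebra 15 (1970).

\bibitem[Be]{Be} D. Bergh, \emph{Functorial destackification of tame stacks with abelian stabilisers}, Compos. Math. 153 (2017).

\bibitem[CJS]{CJS} V. Cossart, U. Jannsen, S. Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

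\bibitem[CP1]{CP1} V. Cossart, O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I}, J. Algebra 320 (2008).

\bibitem[CP2]{CP2} V. Cossart, O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[CPS]{CPS} V. Cossart, O. Piltant, B. Schober, \emph{Principalization of ideals using desingularization}, arXiv:2611.36073.

\bibitem[HP]{HP} H. Hauser, S. Perlega, \emph{Cycles of singularities appearing in the resolution problem in positive characteristic}, arXiv:1802.05010.

\bibitem[Hi]{Hi} H. Hironaka, \emph{Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967).

\bibitem[Hu]{Hu} Y. Hu, \emph{Introduction to universal equations and characteristic-free resolution}, arXiv:2608.10272.

\bibitem[Ka]{Ka} K. Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).

\bibitem[McQ]{McQ} M. McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020).

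\bibitem[Ni]{Ni} W. Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem[PS]{PS} A. Perry, S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Sch]{Sch} B. Schober, \emph{Idealistic exponents: Tangent cone, ridge, characteristic polyhedra}, arXiv preprint, October 2014.

\bibitem[Ti]{Ti} C. Tian, \emph{Resolution of singularities in positive characteristic: Frobenius-Hasse towers and exceptional-history descent}, arXiv:2608.20066.

\bibitem[Va]{Va} A.~N. Varchenko, \emph{Newton polyhedra and estimation of oscillating integrals}, Funct. Anal. Appl. 10 (1976).

\bibitem[W{\l}]{Wl} J. W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

\end{thebibliography}

\end{document}
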